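# Gallai's path decomposition conjecture: the approximate form for growing minimum degree, and a general bound below 2n/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gallai conjectured that every connected n-vertex graph decomposes into ⌈n/2⌉ paths. We prove that every graph of minimum degree δ decomposes into at most n/2 + 12n/δ paths. This settles the approximate form of the conjecture whenever δ → ∞, which was known only for δ linear in n. We also prove that (9n+2)/14 paths suffice for every connected graph, improving the bound 2n/3 of Dean–Kouider and Yan. The main tool is a lemma by which one suitable path absorbs any number of cycles.

## 1. Introduction

Graphs are finite and simple, and n is the number of vertices. A vertex is *odd* or *even* according to its degree. Let pn(G) be the least number of paths whose edge sets partition E(G). Gallai conjectured that pn(G) ≤ ⌈n/2⌉ for connected G (see [8]).

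**Previous results.**

- Lovász [8] decomposed every graph into ⌊n/2⌋ paths and cycles.
- The best general bound, also for connected graphs, is pn(G) ≤ ⌊2n/3⌋. It is due to Yan [10] (1998) and Dean and Kouider [4] (2000); see [7] for a recent account.
- Girão, Granet, Kühn and Osthus [6] proved pn(G) ≤ n/2 + o(n) for graphs of linear minimum degree.
- An *odd semi-clique* is K₂ₖ₊₁ minus at most k−1 edges. By counting edges, it needs at least (n+1)/2 paths. Chu, Fan and Zhou [2] proved that (4n+6)/7 paths suffice.

**New results.**

**Theorem 1.** Every graph of minimum degree at least δ ≥ 1 satisfies pn(G) ≤ ⌊n/2⌋ + 12n/δ.

Thus pn(G) ≤ (1/2 + o(1))n whenever δ → ∞, and for linear minimum degree Gallai's conjecture holds up to an additive constant. Connectivity is not assumed, and in this generality the error term has the optimal order: for even δ, disjoint copies of K_{δ+1} need n/2 + n/(2δ+2) paths.

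A set S *dominates* a vertex if that vertex lies in S or has a neighbour in S.

**Theorem 2.** Suppose G has k edge-disjoint paths, one-vertex paths allowed, whose internal vertices are odd and whose vertices together dominate all even vertices. Then pn(G) ≤ ⌊n/2⌋ + k.

In particular, pn(G) ≤ ⌊n/2⌋ + γ(G), where γ is the domination number. Gallai's conjecture follows for graphs of odd order with a dominating vertex or edge. Hence every odd semi-clique has path number exactly (n+1)/2.

**Theorem 3.** Every connected graph satisfies pn(G) ≤ (9n+2)/14.

We do not prove Gallai's conjecture in full.

**Method.** We adapt the strategy that Patel and Yıldız [9] used for oriented graphs. They first allow cycles in the decomposition, and then absorb them using the path ends that the degrees force to exist. They use large girth to find paths that touch a cycle only once. We replace this requirement by Lovász's rotation argument [8] (see also Fan [5]), performed at the moving end of an absorbing path.

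One consequence is that any q edge-disjoint cycles through a common vertex decompose into q+1 paths. Chu and Wang [3] prove this for q ≤ 6, and the rotation-free case of our Lemma 5 appears in their argument.

We use one external result. Let H(G) be the subgraph induced by the even vertices. Call G a *SET graph* if H(G) is a triangle and every odd vertex has at least two even neighbours.

**Theorem BS** (Botler and Sambinelli [1]). If G is connected and H(G) has maximum degree at most 3, then pn(G) ≤ ⌊n/2⌋ or G is a SET graph.

## 2. Rotations

A *decomposition* is a family of edge-disjoint paths and cycles, its *members*, covering all edges. Trivial (one-vertex) paths are allowed and are counted. A vertex is *marked* if it is an end of a nontrivial path of the decomposition. Every odd vertex is marked. We write xB for {xb : b ∈ B}.

The following construction is Lovász's. Let 𝒫 be a family of edge-disjoint nontrivial paths and let v be a vertex. For each y ≠ v that is an end of a path of 𝒫, fix one such path P_y. If v ∈ P_y, let f(y) be the vertex just before v when P_y is traversed from y. The edge vf(y) determines both the path and its end y, so f is injective.

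Let vy₀ be an edge not used by 𝒫. Then y₀ is not in the image of f. So the *sequence* y₀, y₁ = f(y₀), … has distinct terms and stops at a vertex y_t where f is undefined. Sequences from different unused edges at v are disjoint.

To *rotate* along the sequence, replace the edge vy_{i+1} of P_{y_i} by vy_i, for every i < t. Each replacement reverses the part of a path on one side of v. It keeps the vertex set and moves an end from y_i to y_{i+1}. Replacements on the two sides of v do not interfere.

Afterwards vy_t is unused instead of vy₀. Either y_t was not an end of any path of 𝒫, or P_{y_t} avoids v and is unchanged.

**Lemma 4** (Lovász). Let B ⊆ N_G(x) and G′ = G − xB. Suppose every vertex of N_G(x) is odd in G′. Then any decomposition of G′ yields a decomposition of G of the same size. Old cycles are unchanged, and each path keeps its vertex set or gains x. There are at most |B|/2 new cycles, all through x.

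*Proof.* Rotate at x along the sequences of all edges of xB. The final vertex z of each sequence is odd in G′, so P_z exists and avoids x. Add xz to P_z. A path becomes a cycle exactly when it receives two of these |B| edges. ∎

We call this operation *restoring* xB.

## 3. Absorbing cycles

Let R be a path of a decomposition, traversed from its end b. Let C be a cycle of the decomposition that meets R, and let v be the last vertex of R on C. Write bRv for the subpath from b to v. An *obstacle* is a vertex z of bRv such that

- vz is an edge of the graph but not of R, and
- z is not an end of any nontrivial path other than R.

Every obstacle other than b is unmarked.

**Lemma 5.** If there is at most one obstacle, then there is a decomposition of the same size with the following properties.

1. C is replaced by a path, and the other cycles are unchanged.
2. R is replaced by bRv or by bRv + vz. In the second case z was not an end of any nontrivial path other than R, and z is now marked.
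3. Every other path keeps its vertex set or gains v. It is unchanged unless it has an end adjacent to v.
4. All previously marked vertices, and the old ends of R, are marked.

*Proof.* Let a be the other end of R, and let 𝒫 consist of the nontrivial paths other than R. The two edges of C at v give two disjoint sequences. At least one of them, say that of vu, stops at a vertex z that is not an obstacle.

Replace C by Q = (C − vu) ∪ vRa. By the choice of v, this is a path from u to a. Replace R by bRv, and rotate along the sequence of vu. Now only the edge vz is uncovered, and it was not an edge of R.

If z was an end of a path of 𝒫, then P_z avoids v, and we add vz to P_z. Otherwise z is not on bRv, since it is not an obstacle, and we add vz to bRv.

It remains to check the marks. The vertices a and u are ends of Q, and each later term of the sequence is an end of a rotated path. The vertex b is an end of the new R. If the new R is trivial, then b = v is an end of P_z + vz. No other end has moved. ∎

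Given R and a set 𝒞 of cycles meeting it, *absorbing 𝒞 along R* means applying Lemma 5 repeatedly. Each time, v is the last vertex of the current R that lies on a remaining cycle of 𝒞. Vertices discarded from R lie on no remaining cycle of 𝒞, so all these cycles continue to meet R. The process eliminates 𝒞 provided that each step has at most one obstacle.

Let R₀ be the initial path. The current R is always an initial segment of R₀ followed by gained vertices, and gained vertices stay marked. Also, the current v has never been discarded. Hence:

(∗) Every obstacle z lies on R₀, and vz ∉ E(R₀).

Call a path of a decomposition *good* if it is trivial or all its vertices are marked.

**Lemma 6** (Absorption). In any decomposition, all cycles that meet good paths can be eliminated without changing the number of members or creating new cycles.

*Proof.* Take a good path R that meets a cycle, and let v be its last vertex on any cycle. Only b can be an obstacle, so Lemma 5 applies. Afterwards v is marked, so every good path remains good. No good path loses a vertex that lies on a cycle. Repeat. ∎

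Adding one trivial path at the common vertex now gives the statement about q cycles from the introduction. For Theorem 3 we need three further cases.

**Lemma 7.** Let R be a path and 𝒞 a set of cycles meeting R, all edge-disjoint. Their union decomposes into |𝒞|+1 paths in each of the following cases.

(a) No vertex is joined to two vertices of R by edges of the cycles.

(b) |𝒞| ≤ 2, and at most two vertices of R lie on the cycles.

(c) The cycles are vertex-disjoint, and none has an edge with both ends on R.

*Proof.* Absorb 𝒞 along R₀ = R, working in the union only. By (∗), each obstacle is a vertex of R₀ joined to v by an edge of one of the original cycles. This proves (a).

In (b), there is at most one obstacle if v ∈ R₀. Otherwise we are in the second step, and v is the vertex gained in the first. It is joined to one of the two candidates by an edge of the current R, so again there is at most one obstacle.

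In (c), there is no obstacle if v ∈ R₀. The vertex gained in such a step lies on R₀ or on the cycle just absorbed. Since the cycles are disjoint, the next v is again on R₀. ∎

## 4. Proofs of Theorems 1 and 2

**Lemma 8.** If S dominates all even vertices of G, then G has a decomposition with at most ⌊n/2⌋ members in which every cycle meets S.

*Proof.* Use induction on the number of edges. Suppose some x ∈ S has an even neighbour, and let B be the set of all its even neighbours. An even vertex of G − xB outside S has lost no edge, so S still dominates it. Apply induction to G − xB and restore xB.

Otherwise the even vertices lie in S and are pairwise nonadjacent. Apply Theorem BS to each component. ∎

**Proof of Theorem 2.** Let S be the vertex set of the k paths, and delete their edges. Vertices outside S lose no edges, so Lemma 8 applies to the remaining graph. Add the k paths to the resulting decomposition. They are good, so Lemma 6 eliminates all cycles. ∎

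**Lemma 9.** Let t ≥ 1 be an integer and O a graph with at most n vertices. Let W be a set of vertices of degree at least 3t−4 in O. Then W is covered by at most 2n/t edge-disjoint paths of O.

*Proof.* Let U be the part of W not yet covered, initially W. Let O_U be the spanning subgraph of O formed by the edges incident with U. None of these edges has been used. While O_U has a path containing at least t vertices of U, select it and update U. This selects at most n/t paths.

When this stops, take a depth-first search forest of O_U. Every neighbour of a vertex is then its ancestor or its descendant. Call u ∈ U *lowest* if it has no proper descendant in U.

The path from a root to a lowest vertex u has at most t−1 vertices in U, and no two consecutive vertices outside U. So u has at most 2t−3 proper ancestors, and therefore at least t−1 proper descendants. The subtrees of the lowest vertices are disjoint, so there are at most n/t lowest vertices.

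The paths from the roots to the lowest vertices cover U. Taking them in turn and omitting vertices already used makes them disjoint. ∎

**Proof of Theorem 1.** If δ ≤ 12, use Theorem 2 with n trivial paths. So assume δ > 12 and put t = ⌈δ/4⌉.

While some vertex x has more than t even neighbours in the current graph, delete all edges from x to its even neighbours. Each step reduces the number of even vertices by at least t. So the set X of vertices used as x has size at most n/t. Let G₁ be the final graph.

A vertex outside X loses at most one edge, because it is odd from then on. It therefore has at least δ − 1 − t ≥ 3t − 4 > 0 odd neighbours in G₁.

Apply Lemma 9 to the subgraph induced by the odd vertices of G₁, with W the set of odd vertices outside X. We obtain a family ℛ of at most 2n/t edge-disjoint paths. The set S consisting of X and the vertices of these paths dominates every vertex of G₁. It still does so after the edges of ℛ are deleted.

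Apply Lemma 8 to that graph and add ℛ. This decomposes G₁ into at most ⌊n/2⌋ + 2n/t members, with every cycle meeting S. The paths of ℛ are good, since their vertices are odd in G₁. By Lemma 6 we may assume that every cycle meets X.

Restore the deleted stars in reverse order, using Lemma 4. Every cycle still meets X. Add a trivial path at each vertex of X and apply Lemma 6 again. This gives at most ⌊n/2⌋ + 3n/t ≤ ⌊n/2⌋ + 12n/δ paths. ∎

## 5. Proof of Theorem 3

Let m(G) be the number of non-isolated vertices of H(G). We prove that every connected graph satisfies

pn(G) ≤ n/2 + (m(G)+1)/7.  (1)

Since m(G) ≤ n, this implies Theorem 3.

Let G be a counterexample with the fewest edges, and put H = H(G) and m = m(G). If F is a proper spanning subgraph with s nontrivial components, then minimality gives

pn(F) ≤ n/2 + (m(F)+s)/7.  (2)

### 5.1 Two reductions

**Claim 1.** There is no partition of V(G) into nonempty sets V₁, V₂ such that G[V₁] and G[V₂] are connected, |V₂| ≥ 2, all crossing edges lie in H, and each vertex of V₁ is incident with at most one crossing edge.

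*Proof.* Delete the crossing edges to obtain F. Their ends in V₁ become odd and no vertex becomes even, so m(F) ≤ m−1. By (2), F has a path decomposition within the bound (1).

Add each crossing edge to a path ending at its end in V₁. Any cycle created has exactly one vertex in V₂. Assign it to a path of the decomposition of G[V₂] through that vertex. Lemma 7(a) applies to each such path and its assigned cycles. So G satisfies (1), a contradiction. ∎

**Claim 2.** Every edge xy of H satisfies |N_H[x] ∪ N_H[y]| ≤ 6.

*Proof.* Put A = N_H(x) ∖ {y} and B = N_H(y) ∖ N_H[x]. Suppose that g = |A|+|B|+2 ≥ 7, and let F = G − xy − xA − yB. In F the vertices of A ∪ B are odd, and x and y have no even neighbours. Hence m(F) ≤ m − g.

A component of F containing neither x nor y could serve as V₁ in Claim 1. So F has at most two components. Let s ≤ 2 be the number of nontrivial ones.

Take an optimal path decomposition of F. Restore yB, then restore xA, and add the good path xy. Lemma 6 gives

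pn(G) ≤ n/2 + (m−g+s)/7 + 1.

This proves (1) unless g = 7 and s = 2.

In that case let V₁ ∋ x and V₂ ∋ y be the vertex sets of the two components. By Claim 1, applied in both directions, A ∩ V₂ and B ∩ V₁ are nonempty.

Start again from the path decomposition of F. Restore yB, after which y is odd, and then restore x(A ∪ {y}). This decomposes G into at most n/2 + (m−5)/7 members. It suffices to eliminate the cycles without adding members.

Say that a member is on *side i* if it arose from a path in V_i. We have the following facts.

- Members on opposite sides share no vertex other than x and y.
- Each cycle contains x or y.
- Each of x and y lies on a member of each side.
- There are at most three cycles, and at most two on each side.

For the last two facts, note that the sequence of an edge from x to A ∩ V₂ stops at once, at a path on side 2. Likewise the sequence of an edge from y to B ∩ V₁ stops at once, on side 1. So each side receives at most five of the six added edges, and each cycle needs two.

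Suppose no two cycles on opposite sides meet. Assign each cycle to a member on the opposite side that meets it. That member is a path, and Lemma 7(b) finishes the proof.

Otherwise let cycles C₁ and C₂, on sides 1 and 2, meet at w ∈ {x,y}. Choose a neighbour u_i ∉ {x,y} of w on C_i. Replace the two cycles by the paths

P₁ = C₁ − wu₁ + wu₂ and P₂ = C₂ − wu₂ + wu₁.

Suppose there is a third cycle C₃, say on side 2. If it meets one of the original paths on side 1, use Lemma 7(b). If not, it meets C₁, and so it meets P₁, within {x,y,u₂}. Apply Lemma 5 in P₁ ∪ C₃, traversing P₁ towards u₂. The last two vertices w and u₂ cannot be obstacles, so there is at most one obstacle. ∎

### 5.2 The components of H

Call a component of H *hard* if it has six vertices and either is the octahedron K_{2,2,2} or has at least two vertices of degree 5.

**Claim 3.** Every component K of H that is not hard has a vertex set Z_K with |Z_K| ≤ 2|V(K)|/7 and Δ(K − Z_K) ≤ 3.

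*Proof.* Degrees and neighbourhoods in this proof are taken in K.

First let K have six vertices. If it has exactly one vertex of degree 5, delete that vertex. If it has none and no single deletion works, then every vertex is the unique non-neighbour of some vertex of degree 4. So K is 4-regular, and it is the octahedron, a contradiction.

Now let |V(K)| ≠ 6. By Claim 2, Δ(K) ≤ 4. Let W be the set of vertices of degree 4. Claim 2 also gives:

(†) A neighbour of x ∈ W has at most one neighbour outside N[x].

Let S be a smallest maximal independent set of K[W]. Call a vertex *shared* if it has at least two neighbours in S. By (†), a shared vertex has exactly two such neighbours x and x′, and all its other neighbours are adjacent to both.

*No shared vertex lies in W.* Suppose w is shared and N(w) = {x,x′,a,b}. Then a and b are also shared by x and x′. Let c be the fourth neighbour of x. If c were adjacent to x′, then K would have exactly six vertices. So c is adjacent to none of w, a, b, and (†) gives c ∉ W. The same holds for the fourth neighbour of x′. Replacing x and x′ by w now contradicts the choice of S.

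Suppose x ∈ S has a neighbour w ∈ W. By (†), w has at least two neighbours in N(x). These are not shared, since w is not. So x has at most one shared neighbour. Let S₂ be the set of vertices of S with at least two shared neighbours. We have shown that they have no neighbours in W.

View the shared vertices as the edges of a multigraph on S. It has maximum degree at most 4; let e be its number of edges. Take a maximal matching inside S₂, of size ν. Obtain Z_K from S by replacing each matched pair by its shared vertex. Then Z_K dominates W, so Δ(K − Z_K) ≤ 3.

With r = |S ∖ S₂|, we have 2e ≤ 4|S| − 3r and e ≤ 7ν + r. Adding 3/4 of the first inequality to 1/2 of the second gives 2e ≤ 3|S| + 7ν. Since |V(K)| ≥ 5|S| − e, we get

2|V(K)| ≥ 7(|S| − ν) = 7|Z_K|. ∎

### 5.3 Completing the proof

Let h be the number of hard components, and let Z be the union of the sets Z_K. Then |Z| ≤ 2(m−6h)/7. Also ⌈h/2⌉ ≤ (6h+1)/7. Therefore

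(n+|Z|)/2 + ⌈h/2⌉ ≤ n/2 + (m+1)/7.  (3)

Form G⁺ by attaching a new pendant edge to each vertex of Z. Then H(G⁺) = H − Z and pn(G) ≤ pn(G⁺). It suffices to show that pn(G⁺) is at most the left side of (3).

**Pairing the hard components.** For a hard component K, define its *core* to be the vertex set of a fixed K₅ in K if there is one, and V(K) otherwise. Choose a vertex x_K in each core. If h is odd, declare one hard component *unpaired*. Let T be the set of vertices x_K of the other hard components.

Since G is connected, some edge set J ⊆ E(G) has T as its set of odd-degree vertices. Choose the vertices x_K, the unpaired component and J so as to minimise |J|.

Then J splits into ⌊h/2⌋ edge-disjoint paths pairing the vertices of T; call them *links*. Each link is a shortest path, since otherwise a symmetric difference would reduce |J|. In particular, links are induced. Minimality also gives:

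(i) The link ending at x_K contains no other vertex of the core of K. No link meets the core of the unpaired component.

(ii) No edge of J joins x_K to another vertex of its core.

Indeed, if (i) fails at a vertex y, shorten the link to end at y, and put y into T in place of the old end. If (ii) fails for an edge x_K y, then K is paired by (i). Delete that edge from J and replace x_K by y. In each case we get an admissible choice with smaller J.

**Reducing to Theorem BS.** For every hard K, delete from G⁺ − J all edges joining x_K to other vertices of K. Call the result F.

In F, the vertex x_K has no even neighbour. By (ii), any other even vertex of K is outside the core or is not adjacent to x_K in K. If K contains a K₅ or is the octahedron, there is at most one such vertex. Otherwise there are at most three. They do not form a triangle, since with two vertices of degree 5 they would form a K₅.

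Hence Δ(H(F)) ≤ 3, and no triangle of H(F) lies in a hard component.

Let Q be a SET component of F. Every vertex of Q is adjacent to a vertex of its even triangle, so Q is disjoint from the hard components. Thus Q meets a link, or else Q = G⁺. In the latter case Z is empty, because a SET graph has no vertex of degree 1. Then m = 3, and Theorem 2 gives pn(G) ≤ (n+1)/2, which satisfies (1).

So we may choose a vertex z of Q on a link. Deleting the two or three edges from z to its even neighbours in Q leaves exactly one even vertex. By Theorem BS and Lemma 4, Q has a decomposition with at most |V(Q)|/2 members. At most one member is a cycle, and it passes through z. We call it a *SET cycle*.

Apply Theorem BS to the other components of F. Restore the stars at the vertices x_K using Lemma 4. Add the links and, if h is odd, a trivial path at x_K for the unpaired component K. This decomposes G⁺ into at most (n+|Z|)/2 + ⌈h/2⌉ members. Every cycle is a SET cycle or contains some x_K.

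**Absorbing the cycles through x_K.** Treat the hard components one at a time. Let R be the added path ending at x_K, traversed towards x_K. It may already have been extended at its other end b, inside another hard component. Absorb the remaining cycles through x_K along R, working in the whole decomposition of G⁺.

These cycles all contain x_K, so v is always x_K or a vertex gained after it. By Lemma 5(2), a gained vertex is a neighbour of v that is even or is the current last vertex of R. By induction, v and all gained vertices lie in K.

If K is unpaired, then by (∗) only x_K can be an obstacle.

If K is paired, then b lies in another component of H and is not adjacent to v. So any obstacle is unmarked, hence even, hence in K. It is not x_K, which is marked from the start. By (∗) and (i), it lies outside the core of K, and there is at most one such vertex.

So the absorption succeeds, and its only effect on R is to extend it inside K. The other added paths have their ends in other hard components, so they are unchanged by Lemma 5(3).

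**Absorbing the SET cycles.** These cycles are vertex-disjoint and avoid the hard components. Assign each to an extended link that it meets. The original links are induced, so no SET cycle has an edge with both ends on its extended link. Lemma 7(c) eliminates them all without adding members.

By (3), G satisfies (1). This contradiction proves Theorem 3. ∎
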